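\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\He}{\mathbb H}
\newcommand{\n}{\mathcal N}
\newcommand{\Hd}{\mathcal H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\piL}{\pi^{\rm Lip}}

\title[Homotopy groups under a rank constraint]{Homotopy groups under a rank constraint and Lipschitz homotopy groups of the Heisenberg groups}
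\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far the rank of the derivative can be lowered within a homotopy class. For $N>n$, every class in $\pi_N(\Sp^n)$ contains a $C^1$ map of rank at most $\lfloor N/2\rfloor+1$ everywhere, and for the suspensions of the Hopf maps no Lipschitz representative does better. For $\pi_{n+1}(\Sp^n)$ this is the value conjectured by Guth. At the other extreme, for $n\ge3$ every Lipschitz map $\Sp^N\to\Sp^n$ of rank at most two is null-homotopic. With the same methods we show that for $n\ge 2$ the Lipschitz homotopy group $\piL_k(\He^n)$ of the Heisenberg group is nontrivial for all but finitely many $k$. For $n=2,3$ it is nontrivial exactly when $k\ge n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\n$ be a smooth closed manifold. A Lipschitz map $f:\Sp^N\to\n$ has \emph{rank at most $r$} if $\rank Df\le r$ almost everywhere. For $a\in\pi_N(\n)$ we denote by $\rk(a)$ the least $r$ such that $a$ contains a Lipschitz map of rank at most $r$.

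By Sard's theorem, a smooth map $\Sp^N\to\Sp^n$ of rank less than $n$ is not onto, and so it is null-homotopic. For Lipschitz and $C^1$ maps this argument breaks down, as Kaufman's example \cite{K79} shows. Which homotopy classes are then compatible with a given rank? The question is closely tied to the Heisenberg group $\He^n$, because Lipschitz maps into $\He^n$ have rank at most $n$.

Park and Schikorra \cite{PS22} observe that the integral formulas for rational homotopy groups make sense under a rank restriction. Following \cite{HST14}, they propose these formulas as a source of invariants for Heisenberg groups. Such formulas only see classes of infinite order, and when built from $n$-forms they only exist in the dimensions $N=(L+1)n-L$. In this paper we treat both the rank problem and the Heisenberg groups, with torsion classes included.

We begin with the rank. The $k$-dilation $\sup|\Lambda^kDf|$ vanishes exactly when $f$ has rank less than $k$. Guth \cite{G13} proved that for $N>n$ and $k>\frac{N+1}2$ every class in $\pi_N(\Sp^n)$ contains maps of arbitrarily small $k$-dilation. He also showed that this fails for $k\le\frac{N+1}2$ and the suspended Hopf map $\eta\in\pi_{n+1}(\Sp^n)$. His construction does not produce maps of low rank. The first such maps are due to Goldstein, Haj\l asz and Pankka \cite{GHP20}, who built on work of Wenger and Young \cite{WY14} and lowered the rank by one. For $n\ge4$ these results give
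\[
 \Big\lfloor\frac{n+2}2\Big\rfloor\le\rk(\eta)\le n-1 .
\]
Guth conjectured that the least rank of a $C^1$ representative is $\lfloor\frac{n+3}2\rfloor$; see the discussion in \cite{GHP20}.

Our first result says that above half the dimension the only obstruction is homology.

\begin{theorem}\label{th:main}
Let $r<N<2r$ and let $\n$ be an $r$-connected smooth closed manifold. For $a\in\pi_N(\n)$ the following are equivalent.
\begin{enumerate}
\item[(i)] The class $a$ contains a $C^1$ map $f$ with $\rank Df\le r$ at every point.
\item[(ii)] $\rk(a)\le r$.
\item[(iii)] The Hurewicz image of $a$ in $H_N(\n;\Z)$ is zero.
\end{enumerate}
\end{theorem}

The condition $N<2r$ is sharp, and rank two is rigid in all dimensions.

\begin{theorem}\label{th:lower}
Let $N>n\ge2$ and let $f:\Sp^N\to\Sp^n$ be a Lipschitz map of rank at most $r$.
\begin{enumerate}
\item[(i)] If $2r\le N$, then $\Sq^{N-n+1}$ vanishes on $H^n(\Sp^n\cup_fD^{N+1};\F_2)$.
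\item[(ii)] If $r\le2$ and $n\ge3$, then $f$ is null-homotopic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:guth}
For $N>n\ge2$, every class in $\pi_N(\Sp^n)$ contains a $C^1$ map of rank at most $\lfloor N/2\rfloor+1$ everywhere. If $a$ is one of the three Hopf maps or an iterated suspension of one, then $\rk(a)=\lfloor N/2\rfloor+1$. In particular, Guth's conjecture holds.
\end{corollary}

We turn to $\He^n$ with its Carnot--Carath\'eodory metric. The groups $\piL_k(\He^n)$ were introduced in \cite{DHLT14}. They are defined like the usual homotopy groups, with Lipschitz maps and Lipschitz homotopies. They vanish for $k<n$ \cite{WY10}, and for $n=1$, $k\ge2$ \cite{WY14}. To our knowledge, nontriviality was known in three cases: for $k=n$ \cite{BF09,DHLT14}, for $k=n+1$ and $n\ge 2$ \cite{H18}, and for $k=2n-1$ and $n$ even \cite{HST14}. See also \cite{HMS25}.

Let $\iota:\Sp^n\to P$ be the Postnikov section that is an isomorphism on $\pi_i$ for $i\le n+1$ and has $\pi_i(P)=0$ for $i\ge n+2$.

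\begin{theorem}\label{th:heis}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] The group $\piL_k(\He^n)$ is nontrivial if $k\ge n$ and $k\equiv1$ or $2$ modulo $n-1$. It is also nontrivial for every $k\ge16n+17$. In particular, for $n=2,3$ it is nontrivial if and only if $k\ge n$.
\item[(ii)] If $n\ge4$, then $\pi_k(P\vee\dots\vee P)$ is isomorphic to a subgroup of $\piL_k(\He^n)$, for every $k$ and every finite number of summands.
\end{enumerate}
\end{theorem}

The bound $16n+17$ is not optimized. For $n\ge4$ finitely many degrees stay undecided, and our invariants give no information on the following range.

\begin{question}
Is $\piL_k(\He^n)$ trivial for $n+2\le k\le2n-2$?
\end{question}

The main ingredient for Theorem~\ref{th:main} is the next statement. A \emph{cubical complex} is a union of faces of the boxes of a rectangular lattice in $\R^M$.

\begin{proposition}\label{pr:main}
Let $r<N<2r$ and let $Y\subset\R^M$ be a finite $r$-connected subcomplex of the unit lattice. Every class in $\pi_N(Y)$ with zero Hurewicz image contains a $C^1$ map $\Sp^N\to\R^M$ with values in $Y$ and of rank at most $r$ everywhere.
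\end{proposition}

To prove it, we replace each cube of dimension $q>r$ by cells of dimension at least $q+1$. This is a variant of the Edwards--Walsh resolution from cohomological dimension theory \cite{W81}. When the cube is cut into $R^q$ smaller ones, we show that each of its cells can be mapped over only $O(R^q)$ small cells. Since the cell has room for about $R^{q+1}$ balls of radius $1/R$, iterating the subdivision gives a $C^1$ limit. The iteration goes back to \cite{K79,WY14}, and the idea of counting uncollapsed balls is taken from \cite{WY18}.

Section~\ref{s:construction} contains the proof of Proposition~\ref{pr:main}. In Section~\ref{s:proofs} we deduce Theorem~\ref{th:main} and prove Theorem~\ref{th:lower}. Section~\ref{s:heis} treats the Heisenberg groups, and Section~\ref{s:examples} gives examples. An approximation lemma is proved in the appendix.

\section{Self-similar maps of low rank: Proof of Proposition~\ref{pr:main}}\label{s:construction}

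We first fix a class of maps into cell complexes for which derivatives make sense.

A \emph{tame complex} $E$ consists of a cubical complex $X\subset\R^M$, its \emph{base}, and of \emph{extra cells} $e$ of dimensions $d\ge\dim X+2$. These are attached one after the other by maps $a_e:\Sp^{d-1}\to E^{(d-1)}$, which must be tame in the following sense. Let $\chi_e:\R^d\to E$ be the characteristic map on the unit ball, continued by $\chi_e(x)=a_e(x/|x|)$ for $|x|\ge1$. A continuous map $h$ from a smooth manifold to $E$ is \emph{tame} if locally it is either a smooth map into $\R^M$ with values in $X$, or of the form $\chi_e\circ h'$ with $h'$ smooth.

If a tame map takes values in a subcomplex, then only cells of that subcomplex are needed in this description. Indeed, for any other cell we have $|h'|\ge1$, so $h=a_e(h'/|h'|)$ and we can pass to earlier cells. Continuous maps can be deformed to tame ones, see Lemma~\ref{la:tame}.

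A tame map $\psi:\R^d\to E^{(d)}$ is called \emph{$R$-admissible} if $\psi(x)=\psi(x/|x|)$ for $|x|\ge\frac12$ and the following holds. There are disjoint closed balls $B_i\subset\{|x|<\frac12\}$ of radius $4/R$, similarities $A_i$ of $B_i$ onto $\{|x|\le2\}$, and $d$-cells $e_i$, such that
\[
 \psi=\chi_{e_i}\circ A_i\ \text{ on }B_i,\qquad \psi(\Omega)\subset E^{(d-1)},\quad\text{where }\Omega=\R^d\setminus\bigcup_iA_i^{-1}(\{|x|\le1\}).
\]
Note that $A_i$ has ratio $R/2$. For a cellular chain $c$, let $\|c\|$ be the sum of the absolute values of its coefficients.

\begin{lemma}\label{la:admissible}
There are constants $c_d>0$ with the following property. Let $E$ be a finite simply connected tame complex and $d\ge\dim X+2$. Let $\psi_0:(D^d,\Sp^{d-1})\to(E^{(d)},E^{(d-1)})$ have tame boundary values, and assume that its cellular chain $c$ satisfies $\|c\|\le c_dR^d$. Then $\psi_0$ is homotopic in $E^{(d)}$, relative to $\Sp^{d-1}$, to an $R$-admissible map.
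\end{lemma}

\begin{proof}
Write $c$ as a sum of $\|c\|$ terms $\pm e_i$. If $c_d$ is small, there is room for $\|c\|$ balls $B_i$. Choose the orientation of $A_i$ according to the sign of $e_i$. A map that equals $\chi_{e_i}\circ A_i$ near each $B_i$ and sends the rest of $D^d$ to $E^{(d-1)}$ has chain $c$. By the relative Hurewicz theorem, $\pi_d(E^{(d)},E^{(d-1)})$ is the group of cellular $d$-chains. So $\psi_0$ is homotopic to this map as a map of pairs. Inserting the track of the boundary into a collar makes the homotopy relative to $\Sp^{d-1}$. Finally, apply Lemma~\ref{la:tame} on $\Omega$.
\end{proof}

For the rest of this section fix $r<N<2r$, so that $r\ge2$. We write $\pi^s_i$ for reduced stable homotopy groups. By Freudenthal's theorem, for an $(r-1)$-connected complex the map $\pi_i\to\pi_i^s$ is bijective for $i\le2r-2$ and onto for $i=2r-1$.

Let $X$ be the $r$-skeleton of the unit lattice in $\R^M$. We build a tame complex $E$ with base $X$, in which every extra cell is \emph{carried} by a cube of the lattice. For a cubical complex $A$, let $E(A)$ be the union of $A^{(r)}$ and the cells carried by cubes of $A$. Cubes of dimension at most $r$ carry nothing. Let $\sigma$ be a cube of dimension $q>r$, and suppose that the finite $(r-1)$-connected complex $E(\partial\sigma)$ has been built. We obtain $E(\sigma)$ by attaching finitely many cells of dimensions $q+1,\dots,N+1$, so as to kill $\pi_q,\dots,\pi_N$ in turn. These are the cells carried by $\sigma$. We make the same choices for all translates of $\sigma$, so that $\Z^M$ acts on $E$.

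Since cubes are convex, there is a map $\pi:E\to\R^M$ which is the identity on $X$ and satisfies $\pi(E(\sigma))\subset\sigma$ for all $\sigma$.

\begin{lemma}\label{la:E}
Let $A$ be a finite subcomplex of the lattice.
\begin{enumerate}
\item[(a)] For $i\le N$ there is an exact sequence
\[
 \pi^s_{i+1}(A)\to H_{i+1}(A,A^{(r)})\to\pi^s_i(E(A))\xrightarrow{\pi_*}\pi^s_i(A)\to H_i(A,A^{(r)}),
\]
in which the outer maps are induced by the Hurewicz homomorphism.
\item[(b)] If $A$ is contractible, then $\pi_i(E(A))=0$ for $r<i\le N-1$.
\item[(c)] For every cube $\sigma$ and every $d\le N$, the group $H_d(E(\sigma),E(\partial\sigma))$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
An extra cell has larger dimension than its carrier. So $\pi$ is cellular, and it annihilates the extra cells in the cellular chain complex. Hence the chain complex of the mapping cone $C_A$ of $\pi:E(A)\to A$ maps naturally onto that of $(A,A^{(r)})$. Composing with the Hurewicz map, we get
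\[
 \Theta:\pi_i^s(C_A)\to H_i(A,A^{(r)}),
\]
and $\Theta$ is compatible with Mayer--Vietoris sequences. Call $A$ \emph{good} if $\Theta$ is bijective for $i\le N+1$ and onto for $i=N+2$. Good complexes satisfy (a). By the five lemma, if $A_1$, $A_2$ and $A_1\cap A_2$ are good, then so is $A_1\cup A_2$. Cubes of dimension at most $r$ are good, because both sides vanish. By induction, it remains to show that a cube $\sigma$ of dimension $q>r$ is good if $\partial\sigma$ is.

Apply (a) to the sphere $\partial\sigma$, with $r<i\le N$. The first map is onto, and for $i\le q-1$ the last map is injective. Hence $\pi_i^s(E(\partial\sigma))$ vanishes for $i\le q-1$. For $i\ge q$ it embeds into $\pi_i^s(\Sp^{q-1})$, so it is finite. It follows that
\begin{equation}\label{eq:vanish}
 \pi_i^s(E(\sigma))=0\qquad\text{for }r<i\le N.
\end{equation}
Indeed, for $i\le q-1$ the new cells do not change this group. For $i\ge q$ we have killed $\pi_i$, which maps onto $\pi^s_i$.

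Thus $\pi_i^s(C_\sigma)=\pi_{i-1}^s(E(\sigma))$ vanishes for $i\le N+1$, $i\ne r+1$. The group $H_i(\sigma,\sigma^{(r)})$ vanishes for all $i\ne r+1$. For $i=r+1$ both groups equal $H_r(\sigma^{(r)})$, since $E$ has no $(r+1)$-cells, and $\Theta$ is this identification. So $\sigma$ is good, and (a) is proved.

If $A$ is contractible, then $E(A)$ is $(r-1)$-connected. For $r<i\le N-1$ we get $\pi_i(E(A))=\pi_i^s(E(A))=H_i(A^{(r)})=0$, which is (b).

In (c) only $d\ge r+2$ matters. Then $\pi^s_d(E(\sigma))=0$ by \eqref{eq:vanish}, and $\pi^s_{d-1}(E(\partial\sigma))$ is finite. Since stable homotopy and homology agree rationally, (c) follows.
\end{proof}

Next we lift the dilation $x\mapsto Rx$ to $E$. This is where (c) enters.

\begin{lemma}\label{la:S}
For every sufficiently large integer $R$ there is a map $S:E^{(N)}\to E^{(N)}$ with the following properties.
\begin{itemize}
\item $S(x)=Rx$ on $X$, and $S(p+v)=S(p)+Rv$ for $p\in E^{(N)}$, $v\in\Z^M$.
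\item $S$ maps $E(\sigma)\cap E^{(N)}$ into $E(R\sigma)$ for every cube $\sigma$.
\item $S\circ\chi_e$ is $R$-admissible for every extra cell $e$ of dimension at most $N$.
\end{itemize}
\end{lemma}

\begin{proof}
All constants $C$ in this proof are independent of $R$. We define $S$ on the $d$-cells by induction on $d=r+2,\dots,N$, choosing one cell in each $\Z^M$-orbit. We also maintain the estimate
\begin{equation}\label{eq:count}
 \|S_\#e\|\le CR^{q}\qquad\text{if $e$ is carried by a $q$-cube.}
\end{equation}

Let $e$ be a $d$-cell carried by the $q$-cube $\sigma$. By Lemma~\ref{la:E}(b), the tame map $S\circ a_e$ extends to a map $\psi_0:D^d\to E(R\sigma)^{(d)}$. Let $c$ be its chain. Then $\partial c=S_\#\partial e$, so $\|\partial c\|\le CR^q$ by induction. (For $d=r+2$ we have $\partial c=0$.) By adding attaching spheres of $(d+1)$-cells to $\psi_0$, we may change $c$ by any cellular boundary in $E(R\sigma)$.

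For a cube $\tau$ of $R\sigma$, let $c_\tau$ be the part of $c$ carried by $\tau$, and let $\partial_\tau$ be the differential in the chain complex of $(E(\tau),E(\partial\tau))$. Up to translation there are finitely many of these complexes, and each has finite $H_d$. Choose a linear section of $\partial_\tau$ over its image, and a cycle in each homology class. We see that every $d$-chain $b$ of such a complex is congruent, modulo boundaries, to a chain of norm at most $C(1+\|\partial_\tau b\|)$.

Apply this to the chains $c_\tau$ in order of decreasing $\dim\tau$. Each step changes $c$ only over $\tau$ and its faces. Moreover,
\[
 \partial_\tau c_\tau=(\partial c)_\tau-\sum_{\tau'\supsetneq\tau}(\partial c_{\tau'})_\tau .
\]
So in the end
\[
 \|c_\tau\|\le C\Big(1+\|(\partial c)_\tau\|+\sum_{\tau'\supsetneq\tau}\|c_{\tau'}\|\Big).
\]
There are at most $CR^q$ cubes $\tau$, and each cube has boundedly many faces. Summing over the cubes of one dimension at a time, from the top down, gives $\|c\|\le CR^q$.

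Since $q\le d-1$, we have $CR^q\le c_dR^d$ for large $R$. Lemma~\ref{la:admissible} now defines $S$ on $e$, and \eqref{eq:count} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:main}]
We first construct a continuous map $u:E^{(N)}\to\R^M$ such that
\[
 u|_X={\rm id},\qquad u(p+v)=u(p)+v,\qquad u(E(\sigma)\cap E^{(N)})\subset\sigma,\qquad u\circ S=Ru,
\]
and such that $u\circ h$ is $C^1$ and of rank at most $r$ everywhere whenever $h$ is tame. On $X$ all of this holds, because a smooth map with values in $X$ has rank at most $r$.

Suppose that $u$ is given on $E^{(d-1)}$. Consider families $(u_e)$, indexed by the $d$-cells and compatible with translations, in which $u_e$ is a $C^1$ map from $\R^d$ to the carrier of $e$ and
\[
 u_e(x)=u(a_e(x/|x|))\qquad\text{for }|x|\ge\tfrac12 .
\]
Such families exist by convexity. They form a complete metric space for the $C^1$ distance. With the data $B_i,A_i,e_i,\Omega$ of the admissible map $S\circ\chi_e$, define a new family by
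\[
 \tilde u_e=\begin{cases}R^{-1}\,u\circ S\circ\chi_e&\text{on }\Omega,\\ R^{-1}\,u_{e_i}\circ A_i&\text{on }B_i.\end{cases}
\]
The two formulas agree on the annuli $\Omega\cap B_i$, so $\tilde u_e$ is $C^1$. It has the prescribed values for $|x|\ge\frac12$, because $u\circ S=Ru$ on $E^{(d-1)}$. The first formula does not depend on the family, and $A_i$ has ratio $R/2$. So $(u_e)\mapsto(\tilde u_e)$ is a contraction with constant $\frac12$. Its fixed point extends $u$ to $E^{(d)}$, and $u\circ S=Ru$ persists.

It remains to check the rank. Suppose that there are points with $\rank Du_e(x)>r$, and let $\mu\in(0,\infty)$ be the supremum of $|Du_e(x)|$ over all such pairs $(e,x)$. By induction such a point is not in $\Omega$, so it lies in a ball $B_i$. Then $(e_i,A_ix)$ is a pair of the same kind, and $|Du_e(x)|=\frac12|Du_{e_i}(A_ix)|$. Hence $\mu\le\mu/2$, a contradiction. This completes the construction of $u$.

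Now let $a\in\pi_N(Y)$ have zero Hurewicz image. By Lemma~\ref{la:E}(a), its stabilization comes from $\pi^s_N(E(Y))$. The complex $E(Y)$ is $(r-1)$-connected, so $\pi_N(E(Y))\to\pi_N^s(E(Y))$ is onto. The complex $Y$ is $r$-connected, so $\pi_N(Y)\to\pi^s_N(Y)$ is injective. Therefore $a=[\pi\circ h]$ for some $h:\Sp^N\to E(Y)^{(N)}$, which we may take to be tame. The linear homotopy between $\pi\circ h$ and $u\circ h$ stays in $Y$. Thus $u\circ h$ is the required map.
\end{proof}

\section{Proofs of Theorems~\ref{th:main} and~\ref{th:lower}}\label{s:proofs}

We use two standard facts.

First, if $f$ has rank at most $r$ and $g$ is Lipschitz, then $f\circ g$ has rank at most $r$. In charts, this holds for $f(g+v)$ and almost every $v$ by Fubini's theorem, and minors are weakly continuous as $v\to0$.

Second, a compact metric space $K$ with $\Hd^q(K)=0$ has covering dimension less than $q$ \cite[Chapter VII]{HW}. So its \v Cech cohomology vanishes in degrees $\ge q$, with any coefficients and relative to any closed subset.

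\begin{proof}[Proof of Theorem~\ref{th:main}]
Clearly (i) implies (ii). If $f$ has rank at most $r<N$, then $\Hd^N(f(\Sp^N))=0$ by the area formula. So $f^*$ vanishes on $H^N(\n;\R/\Z)$, which gives (iii).

Assume (iii). Triangulate $\n$ with vertex set $\{1,\dots,M\}$. Let $Y\subset[0,1]^M$ consist of the points whose support is a simplex and whose largest coordinate is $1$. Then $Y$ is a cubical complex homeomorphic to $\n$. The homeomorphism $Y\to\n$ is homotopic to a map that is smooth on a neighborhood of $Y$. Composing this map with the one from Proposition~\ref{pr:main} gives (i).
\end{proof}

As in Guth's inequality for Steenrod squares \cite{G13}, the next proof uses an equivariant cycle in $\Sp^n\times\Sp^n$.

\begin{proof}[Proof of Theorem~\ref{th:lower}(i)]
All coefficients are in $\F_2$. Put $i=2n-N-1$. If $i<0$, the square vanishes for degree reasons, so let $i\ge0$. For a pointed space $Y$, set
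\[
 \Gamma Y=(\Sp^i\times Y\times Y)/\Z_2,\qquad \Gamma'Y=(\Sp^i\times(Y\vee Y))/\Z_2,
\]
where $\Z_2$ acts antipodally on $\Sp^i$ and swaps the factors. Let $\Delta:\RP^i\times Y\to\Gamma Y$ be the diagonal. By the construction of the Steenrod squares \cite[Section 4.L]{Hat}, every $w\in\tilde H^n(Y)$ has an external square $\lambda(w)\in H^{2n}(\Gamma Y,\Gamma'Y)$ with
\[
 \Delta^*\lambda(w)=\sum_jt^{n-j}\times\Sq^jw,
\]
where $t$ generates $H^1(\RP^i)$.

Choose base points preserved by $f$. Let $D=D^{N+1}$, let $C=\Sp^n\cup_fD$, and let $\Phi:D\to C$ be the characteristic map. Let $z$, $[D]$ and $[\Sp^N]=\partial[D]$ be Lipschitz fundamental chains of $\RP^i$, $D$ and $\Sp^N$. Since $N>n$, there is a chain $b$ in $\Sp^n$ with $\partial b=f_\#[\Sp^N]$. The cycle $\Phi_\#[D]+b$ generates $H_{N+1}(C)$. So we must show, for $w\in H^n(C)$, that $\lambda(w)$ vanishes on
\[
 \zeta=\Delta_\#\big(z\times(\Phi_\#[D]+b)\big).
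\]

The quotient $\Gamma\Sp^N/\Gamma'\Sp^N$ is the Thom space of a bundle of rank $2N$ over $\RP^i$, so it has no homology in degree $2n-1$. Hence there is a Lipschitz $2n$-chain $c$ in $\Gamma\Sp^N$ with $\partial c=\Delta_\#(z\times[\Sp^N])$ modulo $\Gamma'\Sp^N$. The pair $(\Gamma D,\Gamma'D)$ has trivial homology, so $\Delta_\#(z\times[D])+c$ is a relative boundary there. Applying $\Gamma\Phi$, we find that $\zeta$ is homologous modulo $\Gamma'C$ to
\[
 \zeta'=(\Gamma f)_\#c+\Delta_\#(z\times b).
\]
This relative cycle is supported in the compact set
\[
 K=\Gamma f(|c|)\ \cup\ \Delta(\RP^i\times\Sp^n)\ \cup\ \Gamma'\Sp^n\ \subset\ \Gamma\Sp^n .
\]
The map $\Gamma f$ has rank at most $i+2r\le2n-1$, so the first piece is $\Hd^{2n}$-null by the area formula. The other two pieces have dimension $i+n<2n$. Thus $\lambda(w)$ restricts to zero on $(K,\Gamma'\Sp^n)$, and so it vanishes on $\zeta'$.
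\end{proof}

For rank two we factor $f$ through the orbit map of a torus action, a map familiar from toric topology.

\begin{proof}[Proof of Theorem~\ref{th:lower}(ii)]
Let $m=n-1\ge2$. Write the points of $\Sp^n\subset\R^m\times\mathbb C$ as $(x,\zeta)$, and put $h=x|x|/|x|_\infty$. Keeping the argument of $\zeta$, we identify $\Sp^n$ with
\[
 \Big\{(h,w)\in[-1,1]^m\times\mathbb C:\ |w|^2=\prod_i(1-h_i^2)\Big\}.
\]
Define $q:(\Sp^3)^m\to\Sp^n$ by
\[
 h_i=|z_i|^2-|z_i'|^2,\qquad w=\prod_i2z_iz_i',
\]
where $(z_i,z_i')\in\Sp^3\subset\mathbb C^2$. If all factors but one are held at $(1,0)$, the image of $q$ is an arc. So $q$ vanishes on homotopy groups, and it suffices to lift $f$ through $q$.

Let $T\subset\Sp^n$ be the set where $h$ lies in two different facets of the cube. On $T$ we have $\zeta=0$ and $x_i=\pm x_j$ for some $i\ne j$. So $T$ lies in the kernels of finitely many linear surjections $L:\R^{n+1}\to\R^3$. Each $L\circ f$ has rank at most two. By the coarea formula, $(L\circ f)^{-1}(-Lv)$ is $\Hd^{N-3}$-null for almost every $v\in\R^{n+1}$. Replace $f$ by the homotopic map $(f+v)/|f+v|$, for a small such $v$. Then $K=f^{-1}(T)$ is $\Hd^{N-3}$-null. By Alexander duality,
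\begin{equation}\label{eq:H2}
 H^2(\Sp^N\setminus K';\Z)=0\qquad\text{for every closed }K'\subset K.
\end{equation}

Write $f=(h,w)$ and $A_i^\pm=\{h_i=\pm1\}\subset\Sp^N$. The function $w/|w|$ is continuous off the union of these $2m$ closed sets. We claim that
\[
 \frac w{|w|}=\prod_i\omega_i^+\omega_i^-\qquad\text{with continuous }\omega_i^\pm:\Sp^N\setminus A_i^\pm\to\Sp^1 .
\]
Indeed, let $A'$ be one of the sets and $A''$ a union of others. A map $\Sp^N\setminus(A'\cup A'')\to\Sp^1$ is the transition function of a complex line bundle over $\Sp^N\setminus(A'\cap A'')$. This bundle is trivial by \eqref{eq:H2}. So the map is a product of two maps defined off $A'$ and off $A''$. Splitting off one set at a time proves the claim. Now
\[
 z_i=\sqrt{(1+h_i)/2}\;\omega_i^-,\qquad z_i'=\sqrt{(1-h_i)/2}\;\omega_i^+
\]
extend continuously to $\Sp^N$, and they define a lift of $f$.
\end{proof}

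\begin{proof}[Proof of Corollary~\ref{co:guth}]
Let $r=\lfloor N/2\rfloor+1$. If $r\ge n$, any smooth representative will do. If $r<n$, Theorem~\ref{th:main} applies, since $H_N(\Sp^n)=0$. The Hopf maps and their suspensions are detected by $\Sq^2$, $\Sq^4$ and $\Sq^8$. So Theorem~\ref{th:lower}(i) gives the lower bound.
\end{proof}

\section{The Heisenberg groups: Proof of Theorem~\ref{th:heis}}\label{s:heis}

We use coordinates $(x,y,z)\in\R^n\times\R^n\times\R$ on $\He^n$. The contact form is $dz-y\cdot dx$, and horizontal lengths are measured by $|dx|^2+|dy|^2$. Left translations are affine maps. For a smooth function $v$ on $\R^n$, the jet $j^1v(x)=(x,\nabla v(x),v(x))$ is horizontal, with Lipschitz constant at most $1+\|D^2v\|_\infty$.

Let $Q=[-2,2]^n$, and identify $\Sp^n$ with $\partial(Q\times[0,1])$, based at a vertex of the bottom face. A pair $p=(v,w)$ of smooth functions, with $w$ supported in $[-1,1]^n$, defines a Lipschitz sphere
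\[
 \alpha_p:\Sp^n\to\He^n,\qquad\alpha_p(x,t)=j^1(v+tw)(x).
\]
Fix a bump function $b\ge0$ supported in $[-1,1]^n$, with $b(0)>0$ and small $C^2$ norm. Put $\alpha=\alpha_{(0,b)}$.

Throughout this section $W=\Sigma V$, where $V$ is obtained from $\Sp^{n-1}$ by attaching finitely many cells of dimension at least $n+2$. Thus $W$ consists of $\Sp^n$ and cells of dimension at least $n+3$. The first lemma extends $\alpha$ over $W$. When $W$ has a single further cell, this is the filling construction of \cite{WY14}.

\begin{lemma}\label{la:extend}
There are a finite simplicial pair $(T,\Sp^n)$, homotopy equivalent to $(W,\Sp^n)$, and a Lipschitz map $G:T\to\{x\in Q\}\subset\He^n$, such that $G|_{\Sp^n}$ is $\alpha$ composed with a based self-map of $\Sp^n$ of degree one.
\end{lemma}

\begin{proof}
\emph{Step 1: subdividing a sphere.} Fix $\varphi\in C_c^\infty((-1,1)^n)$ with $\sum_{k\in\Z^n}\varphi(\cdot-k)=1$. Let $R\ge3$ and $L\ge1$ be integers, and let $p=(v,w)$. We pass from $v$ to $v+w$ in $LR^2$ rounds. In each round we add, one at a time, the functions
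\[
 \frac1{LR^2}\,\varphi(R\,\cdot-k)\,w,\qquad k\in\{-R,\dots,R\}^n .
\]
This gives functions $v=v_0,v_1,\dots,v_J=v+w$, where $J=LR^2(2R+1)^n$. Let $k_i$ be the index used in step $i$. Define the rescaled pair $p_i=(\tilde v_i,\tilde w_i)$ by
\[
 \tilde v_i(x)=R^2v_{i-1}\Big(\frac{k_i+x}R\Big),\qquad\tilde w_i(x)=\frac1L\,\varphi(x)\,w\Big(\frac{k_i+x}R\Big).
\]
There is $C_1=C_1(n)$ such that
\[
 \|D^2v_i\|_\infty\le\|D^2v\|_\infty+C_1\|w\|_{C^2},\qquad\|\tilde w_i\|_{C^2}\le\frac{C_1}L\|w\|_{C^2}.
\]
Fix $L\ge2C_1$. Then the family
\[
 \mathcal A=\{(v,w):\ \|D^2v\|_\infty+2C_1\|w\|_{C^2}\le1\}
\]
contains every $p_i$ whenever it contains $p$. It also contains $(0,b)$.

Let $Q_i=(k_i+Q)/R\subset\operatorname{int}Q$. Let $Z$ be the box $Q\times[0,2J+1]$ with the interiors of the boxes $Q_i\times[2i-1,2i]$ removed. Define
\[
 g_p:Z\to\He^n,\qquad g_p(x,t)=j^1v_i(x)\quad\text{for }2i-1<t\le2i+1 .
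\]
The functions $v_{i-1}$ and $v_i$ agree to first order outside $\operatorname{int}Q_i$. So $g_p$ is Lipschitz, uniformly in $p\in\mathcal A$. In affine coordinates, $g_p$ equals $\alpha_p$ on the outer boundary of $Z$. On the $i$-th inner boundary it equals $\Lambda_i\circ\alpha_{p_i}$, where
\[
 \Lambda_i(x,y,z)=\Big(\frac{k_i+x}R,\frac yR,\frac z{R^2}\Big).
\]
The map $\Lambda_i$ multiplies distances by $1/R$ and maps $\{x\in Q\}$ into itself.

\emph{Step 2: subdividing $W$.} After a homotopy of the attaching maps, $W$ is a tame complex with base $\Sp^n$. Glue a copy $W_i$ of $W$ to the $i$-th inner boundary of $Z$, for every $i$. The result is a tame complex $Z'\simeq W_1\vee\dots\vee W_J$, in which the outer boundary represents the sum of the bottom spheres. Since $W$ is a suspension, it has a pinch map. So the affine map from $\Sp^n$ onto the outer boundary extends to a cellular map $S:W\to Z'$ with $S_\#e=e_1+\dots+e_J$ for every extra cell $e$. Here $e_i$ is the copy of $e$ in $W_i$.

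We have $J\le CR^{n+2}$, while the extra cells have dimension at least $n+3$. For large $R$ we can therefore apply Lemma~\ref{la:admissible} skeleton by skeleton. It makes every $S\circ\chi_e$ $R$-admissible, with one ball $B_i$ for each $e_i$.

\emph{Step 3: iteration.} We construct maps $u^p:W\to\{x\in Q\}$, $p\in\mathcal A$, which extend $\alpha_p$ and satisfy
\[
 u^p=G^p\circ S,\qquad\text{where }G^p=g_p\text{ on }Z\text{ and }G^p=\Lambda_i\circ u^{p_i}\text{ on }W_i .
\]
We also require each $u^p\circ\chi_e$ to be Lipschitz, uniformly in $p$.

Suppose that this is done on $W^{(d-1)}$, and let $e$ be a $d$-cell. The equation prescribes $u_e^p=u^p\circ\chi_e$ on $\Omega$. Outside the interiors of the balls $B_i$, the prescribed map is locally $L_0$-Lipschitz, with $L_0$ independent of $p$. On $B_i$ the equation reads
\[
 u_e^p=\Lambda_i\circ u_e^{p_i}\circ A_i .
\]
Consider families $(u^p_e)_{p\in\mathcal A}$ of continuous maps into $\{x\in Q\}$ that have the prescribed values outside the ball of radius $\frac12$ and have uniformly bounded diameters. Such families exist by affine coning. On them the equation is a contraction for the supremum distance, with constant $1/R$. So it has a solution.

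To see that the solution is Lipschitz, let
\[
 \mu=\sup_{p,\xi,\xi'}\Big(d\big(u_e^p(\xi),u_e^p(\xi')\big)-2L_0|\xi-\xi'|\Big)\in[0,\infty),
\]
and consider the segment from $\xi$ to $\xi'$. An initial or final piece of length $\ell$ inside a ball $B_i$ contributes at most $L_0\ell+\mu/R$ to the distance. On the rest of the segment we replace each chord of a ball by an arc on its boundary, which at most doubles the length. Hence $\mu\le2\mu/R$, so $\mu=0$.

Finally, choose a simplicial pair $(T,\Sp^n)\simeq(W,\Sp^n)$, and embed $T$ as a retract of an open subset $U$ of a Euclidean space. Apply Lemma~\ref{la:tame}, first near $\Sp^n$ with target the base, and then on all of $U$. It deforms $U\to T\to W$ into a tame map $h$ that restricts to a based self-map of $\Sp^n$ of degree one. Put $G=u^{(0,b)}\circ h|_T$.
\end{proof}

The map $\iota:\Sp^n\to P$ extends to $\kappa:W\to P$. The extension is unique up to homotopy, because $\pi_i(P)=0$ for $i\ge n+2$. The next lemma shows that $\kappa$ detects Lipschitz homotopy classes. The use of unrectifiability follows Haj\l asz \cite{H18}.

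\begin{lemma}\label{la:detect}
For all $j,k\ge1$ there is a homomorphism $\pi_k(\bigvee_jW)\to\piL_k(\He^n)$ whose kernel lies in the kernel of $\kappa_*:\pi_k(\bigvee_jW)\to\pi_k(\bigvee_jP)$.
\end{lemma}

\begin{proof}
Let $\mathbf e$ be the first coordinate vector of $\R^n$. Take copies $T_1,\dots,T_j$ of $T$, and map $T_i$ into $\He^n$ by $G$ followed by the isometry $x\mapsto x+5i\mathbf e$. The base points land on a horizontal line in $\{y=0,\ z=0\}$. Joining them along this line, we obtain a polyhedron $\mathbf T\simeq\bigvee_jW$ and a Lipschitz map $G:\mathbf T\to\He^n$. The ordinary and the Lipschitz homotopy groups of a finite polyhedron agree, so $G$ induces the homomorphism.

Let $h:\Sp^k\to\mathbf T$ be simplicial, and assume that $G\circ h$ is Lipschitz null-homotopic. Let $\mathbf T'$ be the simplicial mapping cylinder of $h$, with a cone attached along $\Sp^k$. Then $G$ extends to a Lipschitz map on $\mathbf T'$. It suffices to find a map $\Theta:\mathbf T'\to\bigvee_jP$ whose restriction to $\mathbf T$ is homotopic to $\bigvee_j\kappa$.

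Subdivide $\mathbf T'$ so that $x\circ G$ varies by less than $1$ on each simplex, and let $K$ be the $(n+2)$-skeleton. The group $\He^n$ is purely $(n+2)$-unrectifiable \cite{M04}: Lipschitz images of subsets of $\R^{n+2}$ are $\Hd^{n+2}$-null. The front projection $\Pi(x,y,z)=(x,z)$ maps a ball of radius $\rho$ to a set of Lebesgue measure $C\rho^{n+2}$. Therefore $\Pi G(K)$ is a null set in $\R^{n+1}$. Choose points $(x_i,z_i)\notin\Pi G(K)$ with
\[
 |x_i-5i\mathbf e|<\tfrac12,\qquad 0<z_i<b(x_i-5i\mathbf e).
\]

Define a continuous map $\Phi$ from the complement of these points to $\bigvee_j(D^n/\partial D^n)$ as follows. If $|x-x_i|<\min\{z-z_i,\frac12\}$, then $\Phi(x,z)$ is the point
\[
 \frac{x-x_i}{\min\{z-z_i,\frac12\}}
\]
of the $i$-th sphere. All other points go to the base point. Put $\Theta=\iota\circ\Phi\circ\Pi\circ G$ on $K$.

The image of a simplex meets at most one of the columns $\{|x-5i\mathbf e|\le1\}$. We extend $\Theta$ by induction on the dimension. A simplex that meets no column goes to the base point. A simplex that meets the $i$-th column goes into the $i$-th copy of $P$, which is possible because $\pi_l(P)=0$ for $l\ge n+2$.

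The joining line goes to the base point, and $T_i$ goes into the $i$-th copy of $P$. The front of the bottom sphere of $T_i$ crosses the vertical ray above $(x_i,z_i)$ once. So, with suitable orientations, $\Theta$ is homotopic to $\iota$ on this sphere. By the uniqueness of $\kappa$, it is homotopic to $\kappa$ on $T_i$.
\end{proof}

What remains is homotopy theory. By Ganea's theorem \cite{Ga65}, for simply connected $X$ and $Y$ there is a natural equivalence
\[
 \Omega(X\vee Y)\simeq\Omega X\times\Omega Y\times\Omega\Sigma(\Omega X\wedge\Omega Y).
\]
We need two consequences, both proved by induction on $j$.
\begin{enumerate}
\item[(G1)] If $\Omega f$ has a right homotopy inverse, then so does $\Omega(\bigvee_jf)$.
\item[(G2)] For $j\ge2$, the space $\Omega\Sigma(\Omega X)^{\wedge j}$ is a natural retract of $\Omega\bigvee_jX$.
\end{enumerate}
For (G2) one also uses that $\Sigma A$ is a retract of $\Sigma\Omega\Sigma A$.

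\begin{proof}[Proof of Theorem~\ref{th:heis}]
Put $B=\Omega P$ and $\nu=n-1$.

\emph{Part (ii).} For $n\ge4$, the map $\Sp^{n-1}\to B$ is an isomorphism on $\pi_i$ for $i\le n$, and $\pi_{n+1}(B)=0$. So $B$ has a model made of $\Sp^{n-1}$ and finitely many cells in each dimension $\ge n+2$. Let $V$ be a skeleton of this model, so large that $\pi_k(\bigvee_j\Sigma V)=\pi_k(\bigvee_j\Sigma B)$. Then $\kappa$ is the restriction of the evaluation map $\Sigma\Omega P\to P$, whose loop map has a right inverse. By (G1), $\kappa_*$ has a homomorphic right inverse. Composing it with the homomorphism of Lemma~\ref{la:detect} gives the embedding.

\emph{The degrees $j\nu+1$ and $j\nu+2$.} Take $W=\Sp^n$. By Lemma~\ref{la:detect} it suffices to show that $\iota_*:\pi_k(\bigvee_j\Sp^n)\to\pi_k(\bigvee_jP)$ is not zero. For $j=1$ this is the definition of $P$. For $j\ge2$, by (G2) it suffices to show that the bottom cell $\Sp^{j\nu+1}\to\Sigma B^{\wedge j}$ is not zero on $\pi_k$.

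For $k=j\nu+1$ this is seen in homology, and this case already covers all $k\ge2$ when $n=2$. Let $n\ge3$ and $k=j\nu+2$. The operations $\Sq^1$ and $\Sq^2$ vanish on the bottom class of $P$, hence on that of $B$. By the Cartan formula, $\Sq^2$ vanishes on the bottom class of $\Sigma B^{\wedge j}$. So the bottom cell does not extend over the mapping cone of $\eta$, which means that the image of $\eta$ is not zero.

\emph{The degrees $k\ge16n+17$.} We may assume $n\ge4$. Let $K=K(\Z,\nu)$. The map $B\to K$ is an equivalence at the prime $3$. By (ii) and (G2), it suffices to find $j\ge2$ with $\pi_k(\Sigma K^{\wedge j})_{(3)}\ne0$.

Let $M^a=\Sp^a\cup_3e^{a+1}$ be the Moore spectrum, and put $I=\max\{1,\lfloor(\nu-1)/4\rfloor\}$. We claim that for $1\le i\le I$ there is a stable map
\begin{equation}\label{eq:moore}
 M^{2\nu+4i}\to K\wedge K\qquad\text{that is injective on }H_*(\,\cdot\,;\F_3).
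\end{equation}

Let $i=1$. The class $\alpha_1\in\pi_{\nu+3}(\Sp^\nu)$ has order $3$, so it extends to a map $M^{\nu+3}\to\Sp^\nu$. Let $C$ be its mapping cone. The two upper cells of $C$ are detected by $P^1$ and $\beta P^1$, so $C\to K$ is injective on homology. The subcomplex $(C\wedge\Sp^\nu)\cup(\Sp^\nu\wedge C)$ of $C\wedge C$ is the cone of a map $M^{2\nu+3}\vee M^{2\nu+3}\to\Sp^{2\nu}$, whose two components agree stably up to sign. So $M^{2\nu+4}$ splits off stably, which gives \eqref{eq:moore}.

Let $4i+1\le\nu$. The spectrum $H\Z\wedge H\Z$ is a sum of Eilenberg--MacLane spectra. Since $\beta P^i\ne0$ in $H^*(H\Z;\F_3)$, the group $\pi_{4i}(H\Z\wedge H\Z)=H_{4i}(H\Z;\Z)$ has a summand $\Z/3$. Hence there is a map $M^{4i}\to H\Z\wedge H\Z$ that is injective on homology. Its $2\nu$-fold suspension lifts to $K\wedge K$, because $K\wedge K\to\Sigma^{2\nu}H\Z\wedge H\Z$ is $3\nu$-connected. This proves the claim.

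Now smash eight maps \eqref{eq:moore} with $j-16$ copies of the bottom cell of $K$. The result is again injective on homology. Since $M^a\wedge M^{a'}\simeq M^{a+a'}\vee M^{a+a'+1}$, we obtain nonzero $3$-local classes in $\pi^s_{j\nu+s}(K^{\wedge j})$ for all $j\ge16$ and all
\[
 s=4(i_1+\dots+i_8)+t,\qquad1\le i_l\le I,\quad0\le t\le7 .
\]
These $s$ fill the interval $[32,32I+7]$. This interval contains $[32,31+\nu]$, because $\nu\le8$ if $I=1$, and $\nu\le4I+4$ in general. Every $k\ge16\nu+33=16n+17$ can be written as $j\nu+1+s$ with $j\ge16$ and $32\le s\le31+\nu$. As $s\le j\nu$, Freudenthal's theorem lifts the stable class to $\pi_k(\Sigma K^{\wedge j})$.

The last assertion of (i) follows, since $\piL_k(\He^n)=0$ for $k<n$ by \cite{WY10}.
\end{proof}

\section{Examples and comparison with earlier results}\label{s:examples}

\begin{example}
For the suspended Hopf maps, Corollary~\ref{co:guth} gives the least ranks
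\[
 \Big\lfloor\frac{n+3}2\Big\rfloor\text{ in }\pi_{n+1}(\Sp^n),\qquad\Big\lfloor\frac{n+5}2\Big\rfloor\text{ in }\pi_{n+3}(\Sp^n),\qquad\Big\lfloor\frac{n+9}2\Big\rfloor\text{ in }\pi_{n+7}(\Sp^n).
\]
For instance, the nontrivial class in $\pi_{101}(\Sp^{100})$ contains a $C^1$ map of rank $51$, and no Lipschitz map of rank $50$. The construction in \cite{GHP20} gives rank $99$.
\end{example}

\begin{example}
Small dilation and zero dilation are different conditions. Let $n$ be odd and $k=\frac{n+3}2$. By \cite{G13}, the infimum of the $k$-dilation over $\eta\in\pi_{n+1}(\Sp^n)$ is zero. By Theorem~\ref{th:lower}(i), no Lipschitz map attains it. Similarly, \cite{G13} contains homotopically nontrivial maps $\Sp^N\to\Sp^3$ of arbitrarily small $3$-dilation for infinitely many $N$. By Theorem~\ref{th:lower}(ii), the value zero is never attained. For $N=4$ this was shown in \cite{GHP20}.
\end{example}

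\begin{example}
The degrees $k=(L+1)n-L$ in Theorem~\ref{th:heis} are those of the tree invariants of \cite{PS22} with $L$ arrows and an $n$-form at each vertex. For $L=1$ we get $\piL_{2n-1}(\He^n)\ne0$ for all $n\ge2$, which removes the parity assumption of \cite{HST14}. There are also classes that no real-valued homomorphism detects. For $n\ge4$, the bottom cell in \eqref{eq:moore} with $i=1$ lies in the stable range of $\Sigma K\wedge K$. It gives an element of order $3$ in $\piL_{2n+3}(\He^n)$.
\end{example}

\appendix
\section{From continuous to tame maps}

\begin{lemma}\label{la:tame}
Let $E$ be a finite tame complex and $U$ a smooth manifold without boundary. Let $h:U\to E$ be continuous, and tame near a closed set $C\subset U$. Then $h$ is homotopic to a tame map, by a homotopy that is stationary near $C$.
\end{lemma}

\begin{proof}
Choose a smooth function $t:U\to[0,1]$ that vanishes near $C$, such that $h$ is tame near $C'=\overline{\{t<1\}}$. We argue by induction on the number of extra cells.

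Suppose that there are none. After scaling, the lattice is $\Z^M$. Let $\rho:\R\to\R$ be smooth and nondecreasing, with $\rho=l$ on $[l-\frac14,l+\frac14]$ for each $l\in\Z$, and apply it to each coordinate. Let $h_1:U\to\R^M$ be smooth, within $\frac14$ of $h$, and equal to $h$ near $C'$. Then $(1-t)h_1+t\rho(h_1)$ is smooth. Its value at each point lies in the smallest cube containing the value of $h$. So the linear homotopy stays in $E$.

Otherwise, let $e$ be an extra cell of maximal dimension, and let $O$ be the preimage of the open cell. By a fine approximation on $O$ we may assume that $h$ is smooth there, without changing it near $C'$. Define
\[
 h_1(p)=\chi_e\big((1+t(p))\,x\big)\quad\text{if }p\in O\text{ and }h(p)=\chi_e(x),
\]
and $h_1=h$ elsewhere. Then $h_1$ is homotopic to $h$, and it is tame near the closed set
\[
 C_1=C'\cup h^{-1}\big(\chi_e(\{|x|\le\tfrac12\})\big).
\]
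On $U\setminus C_1$ the map $h_1$ takes values in $E\setminus e$. Choose a closed neighborhood $C_2$ of $C_1$ near which $h_1$ is tame. Apply the induction hypothesis on $U\setminus C_1$, with the closed set $C_2\setminus C_1$.
\end{proof}

\end{document}
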